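# Minimax Inference in Overparameterised Regression under Unknown Source Condition

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how accurately the noise variance, the signal strength and a single coefficient of a Gaussian linear model can be estimated when the dimension $d$ is at least the sample size $n$. The regression parameter is dense, and the covariance is unknown with condition number at most $\kappa$. Up to constants depending only on $\kappa$, the minimax mean squared error for all three quantities is
$$\min\Big\{\frac{d}{d-n},\ \log n\Big\}\; n^{-\omega(d/n,\kappa)},$$
where $\omega$ is an explicit ratio of elliptic integrals. The exponent equals one at $d=n$ and is strictly smaller for $d>n$. Root-$n$ inference therefore ends at the interpolation threshold, however well conditioned the class of covariances is. The obstruction is the source condition, that is, the way the parameter is spread over the principal components. After averaging over rotations, the data reveal a Stieltjes transform of this distribution outside a disc, while the targets depend on its value at a point inside.

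## 1 Introduction

A linear model with more variables than observations cannot in general be estimated without structural assumptions. One may still hope to estimate a few numbers that describe it. The noise variance gives the best achievable prediction error. The signal strength underlies heritability in genetics. A single coefficient measures the effect of a treatment after adjusting for the other variables.

Two cases are well understood. If $d/n$ stays below one and away from it, least squares estimates these quantities with mean squared error $O(1/n)$. If the covariance $\Sigma$ is known, moment estimators keep this rate for every fixed ratio $d/n$ [8, 7]. When $d\ge n$ and $\Sigma$ is unknown, consistent estimators exist in the proportional regime [11], but their known error bounds decay more slowly than any power of $n$. To our knowledge it has remained open whether the parametric rate is attainable there, and what replaces it if not.

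In this work we settle this problem for Gaussian designs with bounded condition number. We start from an idea of Richards, Mourtada and Rosasco [17], who study the prediction error of ridge regression. They show that averaging over rotations reduces a deterministic parameter to its *source condition*, which then enters the error through a weighted Stieltjes transform. We apply the same reduction to the whole law of the data. Inference becomes a problem of analytic continuation, which can be solved sharply.

Our contributions are as follows.

- **Minimax rate for every $d\ge n$.** We give matching upper and lower bounds for the three targets, uniformly in the dimension (Theorem 1).
- **Root-$n$ inference is impossible even for nearly isotropic data.** The lower bound uses covariances that equal the identity outside a subspace of dimension $O(\log n)$. It rests on a finite-sample bound for the distance between two source conditions (Section 3.1).
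- **Polynomial rates are attainable.** A polynomial filter built from a conformal map attains the lower bound over the whole class (Section 3.2).

Section 1.1 reviews earlier work. Section 2 gives the setting and the main theorem, Section 3 presents the two estimates behind it, and Section 4 concludes. All proofs are in the appendix.

### 1.1 Related Literature

**Known or structured covariance.** Root-$n$ estimators of the noise and signal levels are given in [8, 10]. For $d>n$ they use knowledge of $\Sigma$, or an assumption tying the parameter to the spectrum of $\Sigma$. Debiasing methods for coefficients and treatment effects in the proportional regime [2, 5, 6] likewise use information on the covariance. The moment estimators of [7] are root-$n$ consistent when $\Sigma$ is known or the sample covariance is invertible. Under sparsity, minimax confidence intervals are studied in [3].

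**Unknown covariance.** Verzelen and Gassiat [21] show that consistent estimation of the explained variance can fail when $d\ge n^{1+\alpha}$. The closest work is that of Kong and Valiant [11], who approximate $\Sigma^{-1}$ by a polynomial and estimate each term without bias. They show that, for a constant condition number, accuracy $\varepsilon$ takes $d^{1-\Theta(1/\log(1/\varepsilon))}$ samples. Their variance bound for degree $k$ carries a factor $k^{O(k)}$, so for $d\asymp n$ it gives error $\exp(-c\log n/\log\log n)$.

Our estimator follows their plan, and its statistics are of the type used for higher-order influence functions [18]. The choice of polynomial, the variance bound with no loss in the degree, and the matching lower bound are new. For the related nonparametric problem with a rough design, see [1].

**Approximation and analytic continuation.** Pairing polynomial estimators with moment-matching priors is a standard method [13, 4]. Complex analysis was used to identify minimax exponents in population recovery [16]. The role of harmonic measure in analytic continuation is classical [19], and the extremal functions of Lemma 1 are, up to normalisation, the Chebyshev–Blaschke products that go back to Zolotarev [15].

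**Source conditions.** Weighted Stieltjes transforms of sample covariances were computed in [12] and applied to ridge regression in [9, 17]. The rotation argument of Section 2.2 and the model of Section 3 are adapted from [17]. We do not use their asymptotic formulas in any proof.

## 2 Dense Regression with Unknown Covariance

Section 2.1 defines the minimax risk. Section 2.2 gives the reduction to a source measure, Section 2.3 introduces the exponent, and Section 2.4 states the theorem.

### 2.1 Problem Setting

**Linear regression.** We observe $n$ independent pairs
$$y_i=\langle\beta^\star,x_i\rangle+\sigma\epsilon_i,\qquad x_i\sim\mathcal N(0,\Sigma),\qquad \epsilon_i\sim\mathcal N(0,1),$$
with $x_i\in\mathbb R^d$ independent of $\epsilon_i$. Write $Y\in\mathbb R^n$ for the responses and $X$ for the design matrix. For $\kappa>1$, let $\mathcal P_\kappa$ be the class of models with
$$\kappa^{-1}I\preceq\Sigma\preceq I,\qquad \|\beta^\star\|\le1,\qquad 0\le\sigma\le1 .$$

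**Targets.** Let $T$ be one of
$$\sigma^2,\qquad \|\Sigma^{1/2}\beta^\star\|^2,\qquad \langle a,\beta^\star\rangle,$$
where $a$ is a given unit vector. The minimax risk is
$$\mathcal M_T(n,d,\kappa)=\inf_{\widehat T}\ \sup_{\mathcal P_\kappa}\ \mathbf E(\widehat T-T)^2 .$$

**Notation.** Throughout,
$$\gamma=d/n,\qquad \rho=1-1/\kappa,\qquad K=\lceil\kappa\log(4\kappa n)\rceil,$$
so that $\rho^K\le1/(4\kappa n)$. Constants in $\lesssim$ and $\asymp$ depend only on $\kappa$, as does the threshold $n_0$. We write $(n)_j=n(n-1)\cdots(n-j+1)$.

### 2.2 Reduction to Source Measure

Suppose that $\mathbf E y^2=1$, and put $b=\mathbf E[xy]$. Then $x\mid y\sim\mathcal N(yb,\Sigma_0)$ with $\Sigma_0=\Sigma-bb^\top$. Assume $\Sigma_0$ is invertible, with eigenpairs $(1-t_j,v_j)$, and define the *source measure*
$$\nu=\sum_j\langle b,v_j\rangle^2\,\delta_{t_j}.$$
The Sherman–Morrison formula gives
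$$\beta^\star=\sigma^2\Sigma_0^{-1}b,\qquad \frac1{\sigma^2}=1+\int\frac{\nu(\mathrm dt)}{1-t}. \tag{1}$$
Thus $\nu$ records how $\beta^\star$ is spread over the eigenvectors. It plays the role of the source function of [17].

**Proposition 1 (Reduction to source measure).** *Let $O$ be an independent uniformly distributed orthogonal matrix, and let $W=XX^\top$. The conditional law of $XO$ given $(Y,W)$ does not depend on the model. Moreover, for every $n\times n$ matrix $S\succeq0$,*
$$\mathbf E\big[e^{-\operatorname{Tr}(SW)/2}\,\big|\,Y\big]=\prod_j\det\big(I+(1-t_j)S\big)^{-1/2}\ \exp\Big(-\frac12\int Y^\top S\big(I+(1-t)S\big)^{-1}Y\ \nu(\mathrm dt)\Big). \tag{2}$$

Once the eigenbasis is random, the signal therefore enters the data only through a Stieltjes transform of $\nu$ with a matrix argument.

### 2.3 Analytic Continuation

For $\gamma\ge1$ and $\kappa>1$, define
$$\omega(\gamma,\kappa)=\int_\rho^1\frac{\mathrm dt}{\sqrt{t(t-\rho)(\gamma-\rho t)}}\ \Bigg/\ \int_\rho^{\sqrt\gamma}\frac{\mathrm dt}{\sqrt{t(t-\rho)(\gamma-\rho t)}} .$$
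This is the probability that planar Brownian motion started at $1$ reaches the circle $|\zeta|=\sqrt\gamma$ before the segment $[0,\rho]$. For example, $\omega(2,2)\approx0.78$ and $\omega(2,10)\approx0.44$.

The following heuristic explains the geometry. Suppose almost all eigenvalues of $\Sigma$ equal one. The weighted transform of [17] at a spectral parameter $z$ then probes the Stieltjes transform of the source at the point $\zeta$ given by
$$z=1+\gamma-\zeta-\gamma/\zeta,\qquad |\zeta|>\sqrt\gamma .$$
By (1), the point we need is $\zeta=1$. For $\gamma<1$, the ridgeless limit $z\to0$ reaches it. For $\gamma>1$ that limit reaches $\zeta=\gamma$ instead.

We must therefore continue the transform into the disc. It is known to accuracy $n^{-1/2}$ on the circle, and only to constant accuracy near $[0,\rho]$. Interpolating between the two suggests accuracy $n^{-\omega/2}$ at $\zeta=1$.

### 2.4 Main Theorem: Minimax Risk beyond the Interpolation Threshold

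**Theorem 1.** *Fix $\kappa>1$. For all $d\ge n\ge n_0$ and each of the three targets,*
$$\mathcal M_T(n,d,\kappa)\ \asymp\ \min\Big\{\frac d{d-n},\ \log n\Big\}\ n^{-\omega(d/n,\kappa)} .$$

The constants do not depend on $d$, so one formula covers the threshold, the proportional regime and dimensions polynomial in $n$.

**Corollary 1.** *For all $d\ge n\ge n_0$ we have $\mathcal M_T\gtrsim(\log n)/n$. More precisely, for large $n$,*
$$\mathcal M_T\asymp\begin{cases}(\log n)/n & \text{if } d=n,\\[2pt] n^{-\omega(\gamma,\kappa)},\ \text{ with } 0<\omega<1, & \text{if } d=\gamma n \text{ for fixed }\gamma>1,\\[2pt] \Big(\dfrac{\sqrt\kappa-1}{\sqrt\kappa+1}\Big)^{2/\alpha} & \text{if } d=\lceil n^{1+\alpha}\rceil \text{ for fixed }\alpha>0.\end{cases}$$
*In the second case the constants also depend on $\gamma$. In the third they do not depend on $\alpha$.*

The second case gives the exact polynomial rate under proportional asymptotics. The third identifies the constant in the exponent of the sample complexity in [11].

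## 3 Strong and Weak Features Model

The least favourable models have a large bulk of *strong features* that carry no signal, and a few *weak features* that carry all of it. Choose coordinates indexed by $0,\dots,d-1$, with $a$ as axis $0$. Let $y\sim\mathcal N(0,1)$ and, given $y$, let the coordinates of $x$ be independent with
$$x^{(j)}\sim\mathcal N(b_jy,\ 1-t_j).$$
The parameters are as follows.

- Coordinate $0$ has $t_0=\rho$ and a fixed $b_0>0$.
- The weak features $j=1,\dots,m$ have $t_j\in(0,\rho)$ and $b_j=\sqrt{w_j}$.
- The strong features $j>m$ have $t_j=b_j=0$.

We then rotate coordinates $1,\dots,d-1$ by a uniformly distributed orthogonal matrix, drawn once. Let $\mathbf P_w$ be the law of the $n$ samples, averaged over this rotation.

### 3.1 Different Source Conditions Can Be Indistinguishable

We keep the $t_j$ fixed and change only the weights $w$.

**Proposition 2.** *Let $d\ge n\ge n_0$ and $m\le n^{1/4}$. Let $\delta\in\mathbb R^m$ have nonzero entries with $\sum_j|\delta_j|\le1$. Put $w_j(s)=2|\delta_j|+s\delta_j$ and $\mu_k=\sum_j\delta_jt_j^k$. Then*
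$$\mathrm{TV}\big(\mathbf P_{w(0)},\mathbf P_{w(1)}\big)\le\Big(2n\sum_{k<K}\frac{\mu_k^2}{\gamma^{k+1}}\Big)^{1/2}+\sqrt{\frac mn}. \tag{3}$$

The $k$-th moment of the source measure is thus visible only to accuracy $\gamma^{(k+1)/2}/\sqrt n$. By (1), the noise level depends on the sum of all the moments, with no discount.

The proof transfers the effect of changing $w$ onto the strong features, whose number exceeds $n$ by the factor $\gamma$. This transfer is exact because of (2).

### 3.2 Polynomial Filters Attain the Lower Bound

We now return to an arbitrary model in $\mathcal P_\kappa$. Let $q(t)=\sum_{k\le K}q_kt^k$ be a real polynomial, and write $\|q\|_\gamma^2=\sum_kq_k^2\gamma^k$. Define
$$\widehat T_q=\sum_{k\le K}\frac{q_k}{(n)_{k+2}}\ \sum_{i_0,\dots,i_{k+1}\text{ distinct}}\ \lambda_{i_0}^\top\,(I-x_{i_1}x_{i_1}^\top)\cdots(I-x_{i_k}x_{i_k}^\top)\,x_{i_{k+1}}y_{i_{k+1}} .$$
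We take $\lambda_i=y_ix_i$ for the signal strength and $\lambda_i=a$ for the coefficient.

**Proposition 3.** *Let $d\ge n\ge n_0$. For either of these two targets and every model in $\mathcal P_\kappa$,*
$$\mathbf E(\widehat T_q-T)^2\ \lesssim\ \sup_{t\in[0,\rho]}\big|1-(1-t)q(t)\big|^2+\frac\gamma n\,\|q\|_\gamma^2 . \tag{4}$$

The weights $\gamma^{k+1}$ in (4) are the reciprocals of those in (3). This duality is why the two bounds match. The noise variance is estimated by subtracting the estimated signal strength from $\|Y\|^2/n$.

## 4 Conclusion

We determined the minimax risk for the noise variance, the signal strength and a single coefficient in dense Gaussian regression with unknown covariance, for every $d\ge n$. The parametric rate is lost at the interpolation threshold. Beyond it, the rate is governed by a harmonic measure that depends on the aspect ratio and the condition number.

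Some questions remain. The estimator uses the bound $\kappa$, and we have not studied adaptation to it or let $\kappa$ grow. Direct evaluation of $\widehat T_q$ takes time $n^{O(\log n)}$. The lower bound holds for any larger class of designs, but our proof of the upper bound uses Gaussianity.

## A Proofs for the Minimax Risk

Section A.1 proves Proposition 1, and Section A.2 states three lemmas. Sections A.3 and A.4 prove Propositions 2 and 3. Sections A.5 and A.6 prove the theorem and its corollary. The lemmas are proved in Appendix B.

### A.1 Proof of Proposition 1

Two matrices of the same size with the same Gram matrix $XX^\top$ differ by right multiplication by an orthogonal matrix. For fixed $X$, the law of $XO$ therefore depends only on $W$. This is the first claim.

For the second, let $G\sim\mathcal N(\mu,\tau I_n)$. Completing the square gives
$$\mathbf E\,e^{-G^\top SG/2}=\det(I+\tau S)^{-1/2}\exp\Big(-\tfrac12\,\mu^\top S(I+\tau S)^{-1}\mu\Big). \tag{5}$$
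It also shows that reweighting the law of $G$ by $e^{-G^\top SG/2}$ gives
$$\mathcal N\big((I+\tau S)^{-1}\mu,\ \tau(I+\tau S)^{-1}\big). \tag{6}$$
Given $Y$, the vectors $G_j=Xv_j$ are independent with laws $\mathcal N(\langle b,v_j\rangle Y,(1-t_j)I_n)$, and $W=\sum_jG_jG_j^\top$. Multiplying (5) over $j$ gives (2). ∎

### A.2 Preliminaries

The first lemma provides the extremal functions.

**Lemma 1.** *Let $\gamma>1$. We can write $\omega(\gamma,\kappa)=\ell/L$, where*
$$\ell\asymp1,\qquad L-\ell\asymp\log\gamma . \tag{7}$$
*In particular, $1-\omega\asymp(\gamma-1)/\gamma$ and $\gamma^\omega\lesssim1$. For each integer $m\ge0$ there is a function $f_m$, analytic on $|z|<\gamma/\rho$ and real on the real axis, with the following properties.*

1. *$|f_m|\le1$ on $[0,\rho]$, and $|f_m(1)|=\cosh(m\ell)$.*
2. *$\sinh(mL)\le|f_m|\le\cosh(mL)$ on $|z|=\sqrt\gamma$, and $|f_m|\le e^{2mL}$ everywhere.*
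3. *$f_m$ has exactly $m$ zeros $t_1,\dots,t_m$. They lie in $(0,\rho)$ and satisfy $|f_m'(t_j)|\ge m/\sqrt\kappa$.*

The second lemma bounds the variance of a U-statistic whose kernel is a chain of matrices. We apply it to the rows of $X$ for the upper bound and to its columns for the lower bound.

**Lemma 2.** *Let $z_1,\dots,z_N$ be independent standard Gaussian vectors, and let $Z_i=z_iz_i^\top-I$. Fix vectors $u,v$ and a set $\mathcal I$ of $p$ coordinates. Let $\psi$ be a real function of index sequences $c=(c_0,\dots,c_J)$ with $c_1,\dots,c_{J-1}\in\mathcal I$. For $1\le J\le N$, put*
$$U_J=\frac1{(N)_J}\sum_{i_1,\dots,i_J\text{ distinct}}\ \sum_c u_{c_0}v_{c_J}\,\psi(c)\prod_{l=1}^J(Z_{i_l})_{c_{l-1}c_l}.$$
*Statistics of this form are centred, and those of different orders $J$ are uncorrelated. If $8J\le\sqrt p$, then*
$$(N)_J\,\mathbf EU_J^2\le2\sum_cu_{c_0}^2v_{c_J}^2\psi(c)^2+16J\,p^{J-3/2}\|u\|^2\|v\|^2\max\psi^2 . \tag{8}$$

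The third lemma is a Bessel inequality. We write $q[s_1,\dots,s_j]$ for the divided difference of $q$, with repeated nodes allowed.

**Lemma 3.** *For $\gamma\ge1$, any real polynomial $q$ and any $s_1,s_2,\ldots\in[0,1)$,*
$$\sum_{j\ge1}\gamma^{j-1}\Big(q[s_1,\dots,s_j]\prod_{i\le j}(1-s_i)\Big)^2\le2\|q\|_\gamma^2 .$$

### A.3 Proof of Proposition 2

Given $Y$, column $0$ of the design is independent of the others, and its law does not involve $w$. Apply Proposition 1 to the other columns, which we denote by $G_1,\dots,G_{d-1}$ before rotation. It then suffices to compare the laws of $(Y,W)$, where $W=\sum_{j\ge1}G_jG_j^\top$.

Condition on $Y$. Let $\mathbf E_s$ denote expectation under the weights $w(s)$, and put $\mathcal L_s(S)=\mathbf E_se^{-\operatorname{Tr}(SW)/2}$.

**Differentiating the transform.** Put $\tau_j=1-t_j$ and $A=S(I+S)^{-1}$. Then
$$S(I+\tau_jS)^{-1}=A(I-t_jA)^{-1}=\sum_{k<K}t_j^kA^{k+1}+t_j^KA^KS(I+\tau_jS)^{-1}.$$
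Hence (2) gives
$$\frac{\partial_s\mathcal L_s}{\mathcal L_s}=-\frac12\sum_{k<K}\mu_k\,Y^\top A^{k+1}Y-\frac12\sum_{j=1}^m\delta_jt_j^K\,Y^\top A^KS(I+\tau_jS)^{-1}Y. \tag{9}$$

**Representing the derivative.** Let $V_k$ be the average of
$$(I-G_{j_1}G_{j_1}^\top)\cdots(I-G_{j_k}G_{j_k}^\top)$$
over ordered $k$-tuples of distinct strong features. For a weak feature $j$, put $\xi_j=(G_j-\sqrt{w_j(s)}\,Y)/\tau_j$.

After reweighting by $e^{-\operatorname{Tr}(SW)/2}$, the columns remain independent. By (6), each factor $I-G_jG_j^\top$ from a strong feature then has mean $A$, and $\xi_j$ has mean $-\sqrt{w_j(s)}\,S(I+\tau_jS)^{-1}Y$. So (9) says that
$$\partial_s\mathcal L_s(S)=\mathbf E_s\big[\Psi_s\,e^{-\operatorname{Tr}(SW)/2}\big],$$
where
$$\Psi_s=-\frac12\sum_{k<K}\mu_k\,Y^\top V_{k+1}Y+\frac12\sum_{j=1}^m\frac{\delta_jt_j^K}{\sqrt{w_j(s)}}\,Y^\top V_K\,\xi_j .$$

Note that $\Psi_s$ does not depend on $S$. A finite signed measure on the positive semidefinite cone is determined by its Laplace transform. The difference between the laws of $W$ at $s=1$ and $s=0$ is therefore the measure $\int_0^1\mathbf E_s[\Psi_s\mathbf 1\{W\in\cdot\}]\,\mathrm ds$. Averaging over $Y$ yields
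$$\mathrm{TV}\big(\mathbf P_{w(0)},\mathbf P_{w(1)}\big)\le\tfrac12\sup_{s\in[0,1]}\mathbf E|\Psi_s| . \tag{10}$$

**Bounding $\Psi_s$.** Apply Lemma 2 to the $N=d-m-1$ strong columns, with $p=n$ and $\psi\equiv1$. For $n\ge n_0$ and $k\le K$, we have $8k\le\sqrt n$ and $(N)_k\ge d^k/2$. Thus, for fixed $u,v$,
$$\mathbf E(u^\top V_kv)^2\le\frac8{n\gamma^k}\|u\|^2\|v\|^2 .$$

The terms of the first sum in $\Psi_s$ are uncorrelated, and $\mathbf E\|Y\|^4\le3n^2$. That part of $\Psi_s$ therefore has second moment at most
$$6n\sum_{k<K}\mu_k^2\gamma^{-k-1}.$$

For the second sum, $(Y,\xi_j)$ is independent of $V_K$, and $\mathbf E\|Y\|^2\|\xi_j\|^2\le\kappa n^2$. Since $w_j(s)\ge|\delta_j|$, that part has $L^2$ norm at most
$$\sqrt{2\kappa n}\,\rho^K\sum_j|\delta_j|^{1/2}\le\frac{\sqrt{2\kappa nm}}{4\kappa n}\le\sqrt{\frac mn}.$$
Inserting both bounds in (10) proves (3). ∎

### A.4 Proof of Proposition 3

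**Bias.** Put $M=I-\Sigma$ and $b=\Sigma\beta^\star$. The spectrum of $M$ lies in $[0,\rho]$. Because the indices in $\widehat T_q$ are distinct,
$$\mathbf E\widehat T_q=(\mathbf E\lambda_1)^\top q(M)(I-M)\beta^\star,\qquad T=(\mathbf E\lambda_1)^\top\beta^\star .$$
Both $\mathbf E\lambda_1$ and $\beta^\star$ have norm at most one. The squared bias is therefore at most the first term of (4).

**Decomposition.** Work in an eigenbasis of $\Sigma$, with eigenvalues $\tau_c=1-t_c$ for $c=1,\dots,d$. Write
$$x_i=Dz_i,\qquad y_i=\langle r,z_i\rangle .$$
Here $z_i\in\mathbb R^{d+1}$ is standard Gaussian with coordinate $0$ equal to $\epsilon_i$, the matrix $D$ multiplies coordinate $c\ge1$ by $\sqrt{\tau_c}$, and $\|r\|^2\le2$. Then
$$I-x_ix_i^\top=M-DZ_iD^\top,\qquad x_iy_i=b+DZ_ir .$$

Substitute these expressions in $\widehat T_q$ and expand. Classify each term by its number $J$ of factors $Z$, and by whether each of its two end vectors is *fixed* ($a$ or $b$) or *random* ($DZ_ir$). Sample indices that carry no factor $Z$ drop out of the average. The powers of $M$ between the factors are summed using
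$$\sum_kq_k\sum_{k_0+\dots+k_j=k-j}s_0^{k_0}\cdots s_j^{k_j}=q[s_0,\dots,s_j].$$

It follows that $\widehat T_q-\mathbf E\widehat T_q$ is a sum, over at most four types of ends, of series $\sum_{J=1}^{K+2}\pm U_J$. Each $U_J$ is as in Lemma 2, with $N=n$, $\mathcal I=\{1,\dots,d\}$ and
$$\psi(c)=q\big[\text{end nodes},\ t_{c_1},\dots,t_{c_{J-1}}\big]\prod_{l=1}^{J-1}\tau_{c_l}.$$
The ends are described as follows.

- A fixed end contributes the node $t_{c_0}$ or $t_{c_J}$, and its vector is $D^\top a$ or $D^\top b$. These vectors vanish at coordinate $0$, so we may set $t_0=0$.
- A random end contributes no node, and its vector is $r$.

A divided difference with no nodes is read as zero. In all cases $\|u\|^2\le2$ and $\|v\|^2\le2$.

**Variance.** Fix a type of ends. Fix two end indices $c_0,c_*$ and an infinite sequence $c_1,c_2,\ldots\in\mathcal I$. Apply Lemma 3 with the end nodes listed first. There are at most two of them, and each has $1-t\ge1/\kappa$. Hence
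$$\sum_{J\ge1}\gamma^{J-1}\,\psi(c_0,c_1,\dots,c_{J-1},c_*)^2\le\Gamma:=2\kappa^4\gamma\|q\|_\gamma^2 . \tag{11}$$

In particular, $\gamma^{J-1}\max\psi^2\le\Gamma$ for each $J$. Now average (11) over independent uniform $c_1,c_2,\dots$, multiply by $u_{c_0}^2v_{c_*}^2$ and sum over the end indices. This gives
$$\sum_Jn^{1-J}\sum_cu_{c_0}^2v_{c_J}^2\psi(c)^2\le4\Gamma .$$

For $n\ge n_0$ and $J\le K+2$, we have $(n)_J\ge n^J/2$ and $8J\le\sqrt d$. By Lemma 2, the series has variance at most
$$\frac{16\,\Gamma}n+\frac{128\,(K+2)^2\,\Gamma}{n\sqrt d}\ \lesssim\ \frac\gamma n\|q\|_\gamma^2 .$$
The triangle inequality over the types of ends completes the proof. ∎

### A.5 Proof of Theorem 1

To include the threshold $\gamma=1$, we work with
$$\bar\gamma=\max\{\gamma,\ 1+C_0/\log n\},\qquad \Lambda=\frac{\bar\gamma}{\bar\gamma-1},\qquad \bar\omega=\omega(\bar\gamma,\kappa).$$
The constant $C_0=C_0(\kappa)\ge1$ is chosen below, and we assume $\log n\ge C_0$.

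We have $\Lambda\asymp\min\{d/(d-n),\log n\}$. If $\bar\gamma\neq\gamma$, Lemma 1 shows that both $\bar\omega$ and $\omega(\gamma,\kappa)$ are $1-O(1/\log n)$. It is therefore enough to prove
$$\mathcal M_T\asymp\Lambda n^{-\bar\omega}.$$

Below, $\ell$, $L$ and $f_m$ are those of Lemma 1 at $\bar\gamma$. We write $\langle\cdot\rangle$ for the mean over the circle $|z|=\sqrt{\bar\gamma}$. Note that
$$\big\langle|1-z|^{-2}\big\rangle=\frac1{\bar\gamma-1}=\frac\Lambda{\bar\gamma}. \tag{12}$$

#### A.5.1 Upper bound

Let $m=\lfloor\log n/(2L)\rfloor$, so that $e^{2mL}\le n$. Let $P$ be the Taylor polynomial of $f_m$ at $0$ of degree $K$.

By Cauchy's estimate, the $k$-th Taylor coefficient of $f_m$ is at most $n(\rho/\bar\gamma)^k$ in absolute value. Hence $|P-f_m|\le n\kappa\rho^K\le1/4$ on $|z|\le\sqrt{\bar\gamma}$. Lemma 1 then gives $|P(1)|\ge e^{m\ell}/4$, and so
$$\Big|\frac P{P(1)}\Big|\le5e^{-m\ell}\ \text{ on }[0,\rho],\qquad \Big|\frac P{P(1)}\Big|\le5e^{m(L-\ell)}\ \text{ on the circle}.$$

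Take the polynomial
$$q(z)=\frac{1-P(z)/P(1)}{1-z}.$$
By Parseval's identity and (12),
$$\gamma\|q\|_\gamma^2\le\bar\gamma\,\langle|q|^2\rangle\le36\,\Lambda\,e^{2m(L-\ell)} .$$
Proposition 3 now bounds the risk by a constant times
$$e^{-2m\ell}\Big(1+\frac{\Lambda e^{2mL}}n\Big)\le2\Lambda\,e^{2\ell}\,n^{-\bar\omega}\lesssim\Lambda n^{-\bar\omega}.$$

For the noise variance, $\|Y\|^2/n$ estimates $\sigma^2+\|\Sigma^{1/2}\beta^\star\|^2$ without bias and with variance at most $8/n$. This is of no larger order.

#### A.5.2 Lower bound

Let $m=\lceil\log(16\bar\gamma n)/(2L)\rceil$. By Lemma 1,
$$m\lesssim\log n,\qquad |f_m|\ge\sqrt{\bar\gamma n}\ \text{ on the circle},\qquad \frac1{|f_m(1)|}\ge e^{-m\ell}\ge c_1n^{-\bar\omega/2}. \tag{13}$$
Here $c_1>0$ depends on $\kappa$ but not on $C_0$.

Lemma 1 also gives $(1-\bar\omega)\log n\ge c_2C_0$, with $c_2>0$ independent of $C_0$. We fix $C_0$ so large that
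$$n^{-1/2}\le\tfrac12c_1n^{-\bar\omega/2}. \tag{14}$$

Put $h(z)=1/(1-z/\bar\gamma)$. Then $\langle|h|^2\rangle=h(1)=\Lambda$, and $0<h\le\kappa$ on $[0,\rho]$. We use the model of Section 3, with $t_1,\dots,t_m$ the zeros of $f_m$ and
$$b_0^2=\frac\rho{2\kappa^2},\qquad \delta_j=\frac\eta{\sqrt\Lambda}\,\frac{t_j\,h(t_j)}{f_m'(t_j)} .$$
The constant $\eta\le\kappa^{-7/2}/6$ is chosen below. The two hypotheses are $w(0)$ and $w(1)$ from Proposition 2.

**The models belong to $\mathcal P_\kappa$.** Lemma 1 gives $\sum_j|\delta_j|/t_j\le\eta\kappa^{3/2}$. Since $w_j\le3|\delta_j|$,
$$\|b\|^2\le\sum_{j=0}^m\frac{b_j^2}{t_j}\le\kappa^{-2}.$$
By the Cauchy–Schwarz inequality, $bb^\top\preceq I-\Sigma_0$. Hence
$$\kappa^{-1}I\preceq\Sigma_0\preceq\Sigma=\Sigma_0+bb^\top\preceq I .$$
Also $\|\beta^\star\|\le\kappa\|b\|\le1$ and $\sigma^2\le\mathbf Ey^2=1$. These properties are preserved by the rotation.

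**The hypotheses are close.** By the residue theorem,
$$\mu_k=\frac\eta{\sqrt\Lambda}\Big\langle\frac{z^{k+2}h}{f_m}\Big\rangle .$$
Bessel's inequality and (13) give
$$\sum_{k\ge0}\frac{\mu_k^2}{\bar\gamma^{k+2}}\le\frac{\eta^2}\Lambda\Big\langle\Big|\frac h{f_m}\Big|^2\Big\rangle\le\frac{\eta^2}{\bar\gamma n}.$$
Moreover, $(\bar\gamma/\gamma)^K\le e^{C_0K/\log n}\lesssim1$. The right side of (3) is therefore $O(\eta)+\sqrt{m/n}$. We choose $\eta=\eta(\kappa)$ and $n_0$ so that it is at most $1/2$.

**The targets are separated.** Apply the residue theorem to $zh(z)/((1-z)f_m(z))$. Its poles inside the circle are the $t_j$ and $1$, so
$$\sum_j\frac{\delta_j}{1-t_j}=\frac\eta{\sqrt\Lambda}\Big(\frac\Lambda{f_m(1)}+\Big\langle\frac{z^2h}{(1-z)f_m}\Big\rangle\Big).$$
By the Cauchy–Schwarz inequality, (12) and (13), the last mean has modulus at most
$$\frac{\bar\gamma}{\sqrt{\bar\gamma n}}\,\sqrt\Lambda\,\sqrt{\frac\Lambda{\bar\gamma}}=\frac\Lambda{\sqrt n}.$$
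With (13) and (14), this gives
$$\Big|\sum_j\frac{\delta_j}{1-t_j}\Big|\ge\tfrac12\,\eta\,c_1\sqrt\Lambda\,n^{-\bar\omega/2}.$$

By (1), the left side is the difference between the two values of $1/\sigma^2$. Both values lie in $[1,2]$, because $b^\top\Sigma_0^{-1}b\le\kappa\|b\|^2\le1$. So the two values of $\sigma^2$ differ by at least a constant times $\sqrt\Lambda\,n^{-\bar\omega/2}$. The same is true of the other targets, since
$$\|\Sigma^{1/2}\beta^\star\|^2=1-\sigma^2,\qquad \langle a,\beta^\star\rangle=\kappa b_0\,\sigma^2 .$$

None of the three targets depends on the rotation. Le Cam's method [20, Chapter 2] states that if a target is constant on each of two mixtures, with values at distance $\Delta$, then the minimax squared error is at least $\Delta^2(1-\mathrm{TV})/8$. Hence $\mathcal M_T\gtrsim\Lambda n^{-\bar\omega}$. ∎

### A.6 Proof of Corollary 1

By Lemma 1, $1-\bar\omega\ge c/\Lambda$ for some $c=c(\kappa)>0$. Therefore
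$$n\mathcal M_T\gtrsim\Lambda\,e^{c\log n/\Lambda}\ge c\log n .$$
The first two cases follow directly from Theorem 1 and the definition of $\omega$.

For the third, use the function $\chi$ of Section B.1. As $\gamma\to\infty$, we have $\chi(t)=1+O((1+t)/\gamma)$ on $[0,\sqrt\gamma]$. Hence
$$\ell\to\int_\rho^1\frac{\mathrm dt}{\sqrt{t(t-\rho)}}=\log\frac{\sqrt\kappa+1}{\sqrt\kappa-1},\qquad L=\tfrac12\log\gamma+O(1).$$
For $d=\lceil n^{1+\alpha}\rceil$, it follows that
$$\omega\log n\to\frac2\alpha\log\frac{\sqrt\kappa+1}{\sqrt\kappa-1},$$
while $d/(d-n)\to1$. ∎

## B Proofs of the Lemmas

### B.1 Proof of Lemma 1

Let $\chi(t)=\chi_0/\sqrt{\gamma-\rho t}$, with the constant $\chi_0$ chosen so that
$$\int_0^\rho\frac{\chi(t)\,\mathrm dt}{\sqrt{t(\rho-t)}}=\pi .$$
The same integral with $\chi$ replaced by $1$ also equals $\pi$, so $\chi$ takes the value $1$ somewhere on $[0,\rho]$. On $[0,\sqrt\gamma]$ we have $\gamma/\kappa\le\gamma-\rho t\le\gamma$. Hence $\kappa^{-1/2}\le\chi\le\kappa^{1/2}$ on that interval.

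Define
$$\ell=\int_\rho^1\frac{\chi(t)\,\mathrm dt}{\sqrt{t(t-\rho)}},\qquad L=\int_\rho^{\sqrt\gamma}\frac{\chi(t)\,\mathrm dt}{\sqrt{t(t-\rho)}} .$$
Then $\omega=\ell/L$. Since $t/\sqrt\kappa\le\sqrt{t(t-\rho)}\le t$ for $t\ge1$, we obtain (7). The two consequences follow from $L\asymp1+\log\gamma$.

**The conformal map.** By the Schwarz–Christoffel formula [14, Chapter V],
$$\theta(z)=\int_0^z\frac{\chi(t)\,\mathrm dt}{\sqrt{t(\rho-t)}}$$
maps the upper half-plane conformally onto a rectangle $(0,\pi)\times(0,L')$, and extends continuously to the boundary. The intervals $[0,\rho]$, $[\rho,\gamma/\rho]$, $[\gamma/\rho,\infty]$ and $[-\infty,0]$ go to the bottom, right, top and left sides. In particular,
$$\theta(1)=\pi+i\ell,\qquad \theta(\sqrt\gamma)=\pi+iL .$$

The inversion $z\mapsto\gamma/\bar z$ exchanges $0$ with $\infty$, and $\rho$ with $\gamma/\rho$. An anticonformal self-map of the half-plane is determined by three boundary values. So the inversion corresponds under $\theta$ to reflection in the horizontal midline of the rectangle. Consequently $L'=2L$, and $\operatorname{Im}\theta=L$ on the semicircle $|z|=\sqrt\gamma$.

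**The functions $f_m$.** Put $f_m=\cos(m\theta)$. It is real on the left, bottom and right sides of the rectangle. By Schwarz reflection, it extends analytically to $\mathbb C\setminus[\gamma/\rho,\infty)$.

Properties 1 and 2 follow from the values of $\theta$ above and the inequalities
$$\sinh|\operatorname{Im}w|\le|\cos w|\le\cosh(\operatorname{Im}w).$$
The zeros of $f_m$ are the points of $(0,\rho)$ where $\theta=(j-\frac12)\pi/m$, for $j=1,\dots,m$. At these points $|f_m'|=m\theta'\ge m/\sqrt\kappa$. ∎

### B.2 Proof of Lemma 2

The $Z_i$ are independent and centred. Two tuples of sample indices therefore give uncorrelated terms unless they consist of the same samples. This proves the first assertions.

For (8), recall that for indices $e,f,g,h$,
$$\mathbf E[Z_{ef}Z_{gh}]=\mathbf 1_{e=g}\mathbf 1_{f=h}+\mathbf 1_{e=h}\mathbf 1_{f=g}.$$
Take two copies of the path with vertices $0,\dots,J$, carrying index sequences $c$ and $c'$. Then $(N)_J\mathbf EU_J^2$ is a sum over the $J!\,2^J$ ways of matching the edges of the first copy to those of the second, with an orientation for each edge.

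Each matching imposes $2J$ equalities between entries of $c$ and entries of $c'$. Draw these as a bipartite multigraph on the vertices of the two copies. Interior vertices have degree two, and the four end vertices have degree one. The components are therefore two paths and some cycles. Let $k$ be the number of interior vertices of the first copy that do not lie on a cycle of length two.

**The case $k=0$.** All adjacencies between edges are preserved, so the matching is the identity or the reversal. The identity contributes $\sum_cu_{c_0}^2v_{c_J}^2\psi(c)^2$. The reversal contributes at most as much, by the Cauchy–Schwarz inequality.

**The case $k\ge1$.** A cycle of length greater than two uses at least two of the $k$ vertices. So there are at most $(J-1-k)+k/2$ cycles, and each gives a free index with $p$ values. The two paths together give a factor of at most $\|u\|^2\|v\|^2$. Such a matching therefore contributes at most
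$$p^{J-1-k/2}\,\|u\|^2\|v\|^2\max\psi^2 .$$

The matching is determined by the choice of the $k$ vertices, together with an ordering and an orientation of the $k+1$ blocks into which they cut the path. The number of choices is at most
$$\binom{J-1}k(k+1)!\,2^{k+1}\le2(4J)^k .$$
Finally, $\sum_{k\ge1}2(4J/\sqrt p)^k\le16J/\sqrt p$ when $8J\le\sqrt p$. This proves (8). ∎

### B.3 Proof of Lemma 3

For a polynomial $f$, let $Bf(z)=(f(z)-f(0))/z$. Then
$$\gamma\|Bf\|_\gamma^2=\|f\|_\gamma^2-f(0)^2 ,$$
so $B$ has norm at most one. The operator $\Delta_sf(z)=(f(z)-f(s))/(z-s)$ equals $(I-sB)^{-1}B$, as one checks on monomials. Hence
$$(1-s)\|\Delta_sf\|_\gamma\le\|Bf\|_\gamma .$$

Define $g_0=q$ and $g_j=\sqrt\gamma\,(1-s_j)\,\Delta_{s_j}g_{j-1}$. The two displays give
$$\|g_j\|_\gamma^2\le\|g_{j-1}\|_\gamma^2-g_{j-1}(0)^2,$$
and therefore $\sum_{j\ge0}g_j(0)^2\le\|q\|_\gamma^2$.

The $j$-th term of the sum in the lemma is the square of $(1-s_j)\,g_{j-1}(s_j)$. Since $f(s)=f(0)+s\,\Delta_sf(0)$, this number equals
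$$(1-s_j)\,g_{j-1}(0)+\frac{s_j}{\sqrt\gamma}\,g_j(0).$$
By convexity, its square is at most $g_{j-1}(0)^2+g_j(0)^2$. Summing over $j$ completes the proof. ∎
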